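\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rS}{\mathrm{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\renewcommand\labelenumi{\rm(\roman{enumi})}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
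\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Irrationality of del Pezzo varieties of degree one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex del Pezzo variety of degree~$1$ or~$2$ and dimension at least~$3$ is never rational, and in fact is not ruled. The same holds for all smooth weighted hypersurfaces of degree at least~$4$ and dimension at least~$3$ other than linear cones, and for some nodal ones.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

A \emph{del Pezzo variety} is a projective variety~$X$ of dimension~$n$ with terminal singularities such that $-K_X=(n-1)A_X$ for an ample Cartier divisor~$A_X$. Its \emph{degree} is~$A_X^n$. Building on the work of Fano, Iskovskikh and Fujita, Kuznetsov and Prokhorov~\cite{KP} classified these varieties and attached a Dynkin type to each of them. Their description shows that, for $n\ge3$, the non-conical varieties of types~$\mathrm A$ and~$\mathrm D$ are rational. Those of types $\mathrm E_6$, $\mathrm E_7$ and~$\mathrm E_8$ are birational to hypersurfaces
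\[
X_3\subset\PP^{n+1},\qquad X_4\subset\PP(1^{n+1},2),\qquad X_6\subset\PP(1^n,2,3),
\]
which are the del Pezzo varieties of degree $3$, $2$ and~$1$. So the rationality problem concerns these three series. We solve it for the smooth members of the last two. Recall that a variety is \emph{ruled} if it is birational to a product $Y\times\PP^1$.

\begin{theorem}\label{thm:dp}
Let $X$ be a smooth del Pezzo variety of dimension $n\ge3$ and degree~$1$ or~$2$. Then $X$ is not ruled. In particular, $X$ is not rational.
\end{theorem}

For threefolds this was proved by C.~Voisin~\cite{Vo} in degree~$2$, using the intermediate Jacobian, and by M.~Grinenko~\cite{Gr} in degree~$1$, using maximal singularities. We quote Voisin's theorem and prove all the other cases. In dimension~$4$ the theory of atoms~\cite{KKPY} gives irrationality of many Fano weighted complete intersections, see~\cite{CHL}. Degeneration methods, starting with~\cite{Ko}, treat \emph{very general} members of a family. They disprove stable rationality for quartic double fourfolds~\cite{HPT}, for weighted hypersurfaces of small index~\cite{Ok}, and for ordinary hypersurfaces of degree at least~$4$ in any dimension~\cite{Ho,BBPZ}. In Theorem~\ref{thm:dp} there is no generality assumption and no bound on the dimension.

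Smooth del Pezzo varieties of degree at least~$4$ are rational, so we obtain the following.

\begin{corollary}
Let $X$ be a smooth del Pezzo variety of dimension $n\ge3$ which is not a cubic hypersurface. Then $X$ is rational if and only if it has type~$\mathrm A$ or~$\mathrm D$.
\end{corollary}

The natural setting for the proof is wider.

\begin{definition}\label{def:wh}
Let $G=\Gm$ act on $\CC^{n+2}$ with positive weights $w_0,\dots,w_{n+1}$, and let~$F$ be an irreducible weighted homogeneous polynomial of degree $d>\max w_i$. If $G$ acts freely on $\hX=\{F=0\}\setminus\{0\}$, we call $X=\hX/G$ a \emph{weighted hypersurface} of degree~$d$. We set $\iota=\sum w_i-d$.
\end{definition}

In other words, $X$ avoids the orbifold points of the weighted projective space and is not a linear cone. By~\cite[Theorem~1.2]{KP} the del Pezzo varieties $X_4$ and~$X_6$ are weighted hypersurfaces with $\iota=n-1$.

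\begin{theorem}\label{thm:wh}
A smooth weighted hypersurface of dimension $n\ge3$ is not ruled if
\begin{equation}\label{eq:main}
2\iota\le(d-1)(n-2).
\end{equation}
\end{theorem}

The inequality~\eqref{eq:main} fails only for quadrics, cubics and quartic double solids (see~\S\ref{ss:smooth}). The proof also allows some singularities.

\begin{theorem}\label{thm:nodal}
Let $X$ be a weighted hypersurface of dimension $n\ge3$ satisfying~\eqref{eq:main}, with only ordinary double points. Assume that their vanishing cycles form a part of a basis of $H_n(X',\ZZ)$, where $X'$ is a nearby smooth hypersurface. Then $X$ is not ruled. In particular, one-nodal del Pezzo varieties of degree~$1$ with $n\ge3$, and of degree~$2$ with $n\ge4$, are not rational.
\end{theorem}

Our obstruction comes from counting rational curves modulo~$2$. The fibres of a ruling are singled out by contact conditions with the base locus of a linear system, and these conditions define a cycle in a space of jets of maps $\PP^1\to\hX\cup\{0\}$. We construct an $\FF_2$-valued function~$\sigma$ on such cycles, by induction on the degree~$e$ of the curves. The inductive step is localization with respect to the involution $t\mapsto-t$, which halves the degree. The step is possible if the localization formula has no poles, and this follows from two facts. First, the formula gives zero for conditions imposed along a divisor of degree less than $(d-1)e$. Second, by a Lefschetz property a pole would already occur for a divisor of degree less than $2\iota e/(n-2)$. This is the origin of~\eqref{eq:main}. Finally, a ruling produces two rationally equivalent cycles on which $\sigma$ takes different values.

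Several ideas are borrowed. Divisibility of the number of rational curves through a point was used by J.~Koll\'ar~\cite{Ko}, and the birational behaviour of Gromov--Witten invariants with a point insertion was studied in~\cite{HLR}. Curves with base points and the rotation of~$\PP^1$ come from the theory of quasimaps~\cite{Gi,CKM}, and the use of finite jets near a base point follows~\cite{Dr}. The recursion for~$\sigma$ is modelled on quantum Steenrod operations, see~\cite{SW}. The groups in~\S\ref{sec:pure} are a variant of the pure part of the weight complex of~\cite{GS}. The proof itself uses only intersection theory and topology.

\medskip
The paper is organized as follows. In~\S\ref{sec:pure} we define pure classes and prove a Lefschetz property for symmetric powers. In~\S\ref{sec:jets} we introduce the spaces of jets and prove the main estimate. In~\S\ref{sec:sigma} we construct the function~$\sigma$. In~\S\ref{sec:proofs} we prove the theorems stated above.

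\medskip
{\parindent=0pt\bf Conventions.}
We work over~$\CC$. Chow groups and cohomology have coefficients in~$\FF_2$ unless stated otherwise. We use the equivariant Chow groups of~\cite{EG}, and the refined Gysin maps, localized Euler classes and excess intersection formula of~\cite[Chapters~6 and~14]{Fu}. A \emph{torsion-free variety} is a smooth projective variety, possibly disconnected, whose integral cohomology has no torsion.

\section{Pure classes}\label{sec:pure}

We need classes that extend from open subsets, as algebraic cycles do, and that satisfy the Lefschetz theorem, as cohomology classes do.

\subsection{Definition and basic properties}
Let a diagonalizable group~$K$ act on a quasi-projective scheme~$Y$. Define
\[
\rP^K(Y)=\Big(\bigoplus_W\CH^K(W\times Y)\otimes H^*(W)\Big)\Big/\big\langle (Z\circ\gamma)\otimes\alpha-Z\otimes\gamma_*\alpha\big\rangle .
\]
Here $W$ runs through smooth projective varieties with trivial action, and $\gamma$ runs through algebraic correspondences between them. Elements of $\rP^K(Y)$ are called \emph{classes}. The \emph{dimension} of $Z\otimes\alpha$ is $2\dim Z-\deg\alpha$; so dimensions and codimensions of classes are real ones. Taking $W$ to be a point, we see that every element of $\CH^K(Y)$ gives a class.

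Proper direct images, flat pullbacks, refined Gysin maps and Chern classes commute with correspondences in the variable~$W$. Hence they act on classes and satisfy the usual identities.

\begin{lemma}\label{lem:pure}
Let $K$ be a torus.
\begin{enumerate}
\item If $Y'\subset Y$ is closed and invariant, then $\rP^K(Y')\to\rP^K(Y)\to\rP^K(Y\setminus Y')\to0$ is exact. Pullback along an equivariant affine bundle is bijective.
\item If $K\times\Gm$ acts on~$Y$, then $\rP^{K\times\Gm}(Y)\to\rP^K(Y)$ is surjective. Its kernel consists of the multiples of the first Chern class of the standard character of~$\Gm$.
\item If $\mu_2$ acts trivially, then $\rP^{K\times\mu_2}(Y)=\rP^K(Y)[u]$, where $u$ is the first Chern class of the nontrivial character.
\item There are no nonzero classes of dimension greater than $2\dim Y$ in $\rP^K(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three statements hold for the Chow groups of $W\times Y$, and the construction of~$\rP$ is right exact. For~(iv) we may replace $Y$ by a nonempty invariant open subset, by~(i) and noetherian induction. So let $Y=U\times K/K'$ with $U$ smooth. Then $\rP^K(Y)$ is generated by $\rP(U)$ under Chern classes of characters. For a smooth compactification~$V$ of~$U$ we have $\rP(V)=H^*(V)$ by definition, and $\rP(U)$ is a quotient of this group.
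\end{proof}

\subsection{A Lefschetz property}
Consider a variety of the form
\begin{equation}\label{eq:U}
U=(Y_1\times\dots\times Y_\kappa\times\Omega)/\Gamma,
\end{equation}
where the $Y_i$ and $\Omega$ are smooth, and the finite group~$\Gamma$ permutes equal factors~$Y_i$ and acts freely on~$\Omega$. For a subgroup $\Gamma'\subset\Gamma$ and a nonempty $\Gamma'$-stable set~$I$ of indices we have maps
\[
\Big(\prod_{i\notin I}Y_i\times\Omega\Big)\Big/\Gamma'\longleftarrow\Big(\prod_iY_i\times\Omega\Big)\Big/\Gamma'\longrightarrow U .
\]
A class on~$U$, or a cycle on $W\times U$, is \emph{degenerate} if it is a sum of elements obtained by pulling back along such a left arrow and pushing forward along the right one. One can always enlarge $\Gamma'$ to the stabilizer of~$I$.

We say that $U$ is \emph{$c$-good} if there are a torsion-free compactification $V\supset U$, a torsion-free variety~$V_1$, and a cycle~$\gamma$ on $V_1\times V$, such that $\gamma_*H^*(V_1)$ contains $H^{<c}(V)$ and $\gamma|_{V_1\times U}$ is degenerate. This applies in particular to a single variety~$Y_1$, with $\Gamma$ trivial and $\Omega$ a point.

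\begin{lemma}\label{lem:cone}
If $X$ is a smooth weighted hypersurface of dimension $m\ge2$, then $\hX$ is $m$-good.
\end{lemma}

\begin{proof}
The space $\hX$ is $(m-1)$-connected~\cite[Theorem~5.2]{Mi}. So in degrees less than~$m$ the cohomology of~$X$, with any coefficients, is that of~$\PP^\infty$. By Poincar\'e duality $X$ is torsion-free. Compactify $\hX$ to a $\PP^1$-bundle $V\to X$ by adding two sections. The difference of their classes is the hyperplane class. Hence $H^{<m}(V)$ is spanned by~$1$ and by direct images from the sections. Take for $V_1$ the disjoint union of a point and the two sections.
\end{proof}

For an integer~$N$ put $\Omega_N=(\PP^N\times\PP^N)\setminus\Delta$ and $\rS U=(U\times U\times\Omega_N)/\mu_2$, where $\mu_2$ swaps the factors. This variety has the form~\eqref{eq:U} for the group $\Gamma\wr\mu_2$.

\begin{lemma}\label{lem:square}
If $U$ is $c$-good and $N>c$, then $\rS U$ is $2c$-good.
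\end{lemma}

\begin{proof}
Take $V$, $V_1$, $\gamma$ as above, and put $M=V\times\PP^N$ and $M_1=V_1\times\PP^N$. We also write~$\gamma$ for the correspondence $\gamma\times\mathrm{id}$ from $M_1$ to~$M$. The Hilbert squares $M^{[2]}$ and $M_1^{[2]}$ are torsion-free by a theorem of Totaro~\cite{To}, and $M^{[2]}$ compactifies $\rS U$. Let $E=\PP(T_M)\subset M^{[2]}$ be the exceptional divisor. In degrees less than~$2c$ we have
\[
H^*(M^{[2]}\setminus E)=H^*(\rS V)=H^*_{\mu_2}(M\times M).
\]
The last group is spanned by the transfers of products $\alpha\otimes\beta$ and by the classes $v^j\rS(\alpha)$. Here $v$ generates $H^1(B\mu_2)$, and $\rS(\alpha)$ is the external square, which is additive modulo transfers. On the diagonal the transfers restrict to zero, and $v^j\rS(\alpha)$ restricts to
\begin{equation}\label{eq:steenrod}
\sum_iv^{\,j+\deg\alpha-i}\,\mathrm{Sq}^i\alpha .
\end{equation}
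When $\alpha$ runs through a homogeneous basis, the classes~\eqref{eq:steenrod} are linearly independent; see~\cite[Chapters~VII and~VIII]{SE}. The odd squares vanish because $M$ is torsion-free.

The boundary of a tubular neighbourhood of~$E$ is the real projectivization of~$T_M$. Its cohomology is free over $H^*(M)$ with basis $v^i$, $i<2\dim M$, and the image of $H^*(E)$ is generated by $H^*(M)$ and~$v^2$. By the Mayer--Vietoris sequence, the transfers and the classes $v^j\rS(\alpha)$ with $j+\deg\alpha$ even extend to~$M^{[2]}$. In degrees less than~$2c$ they span all the classes that extend.

Now consider three correspondences to~$M^{[2]}$:
\begin{itemize}
\item the inclusion of~$E$;
\item the correspondence from $M_1\times M$ which, away from~$E$, is $\gamma\times\mathrm{id}$ followed by the transfer;
\item the correspondence from $M_1^{[2]}$ obtained as the closure of the cycle $\gamma\times\gamma$ on $\rS(V_1\times V)\subset\rS V_1\times\rS V$.
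\end{itemize}
Their sources are torsion-free, and their restrictions to $\rS U$ are degenerate. The first gives all classes that vanish outside~$E$. The second gives the transfers of degree less than~$2c$, since one of the two factors has degree less than~$c$. The third takes an extension of $v^j\rS(\alpha_1)$ to an extension of $v^j\rS(\gamma_*\alpha_1)$. As $\gamma_*$ preserves the parity of degrees, it gives the remaining generators of degree less than~$2c$.
\end{proof}

\begin{proposition}\label{prop:lef}
In~\eqref{eq:U} let each $Y_i$ be $c_i$-good. Let $\Gamma=\prod_l\mathfrak S_{m_l}$, where each $\mathfrak S_{m_l}$ either permutes its own set of $m_l$ equal factors~$Y_i$ or acts only on~$\Omega$. Assume that $\Omega$ is open in a representation of~$\Gamma$ and maps equivariantly to the product of the spaces of $m_l$ distinct ordered points of~$\PP^1$. Let $G$ act on the $Y_i$ and on~$\Omega$, commuting with~$\Gamma$. Then every class in $\rP^G(U)$ of codimension less than $\sum c_i$ is degenerate.
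\end{proposition}

\begin{proof}
First forget~$G$. Direct image along an \'etale covering of odd degree is surjective, so we may replace $\Gamma$ by a Sylow $2$-subgroup. This is a product of iterated wreath products of groups of order~$2$. Start with the $Y_i$ and with points, and apply the operation~$\rS$ and products in the pattern prescribed by~$\Gamma$, with $N$ large. We get a variety $U'=(\prod Y_i\times\Omega')/\Gamma$. It is $(\sum c_i)$-good by Lemma~\ref{lem:square} and the K\"unneth formula. By Lemma~\ref{lem:pure}(i) the proposition holds for~$U'$.

Each factor $\Omega_N$ of~$\Omega'$ corresponds to two blocks of points of the same size~$m$, which are exchanged by~$\Gamma$. These blocks define two distinct points of $\mathrm{Sym}^m\PP^1\subset\PP^N$. So we have an equivariant map $\Omega\to\Omega'$, and hence a map $U\to U'$. Pullback along it preserves degenerate classes. It is surjective, because every element of $\CH(W\times U)$ comes from $\CH^\Gamma(W\times\prod Y_i)$, as $\Omega$ is open in a representation.

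Now take $G$ into account. Degenerate classes lift to degenerate equivariant classes by Lemma~\ref{lem:pure}(ii). So a class of codimension less than $\sum c_i$ is the sum of a degenerate class and the product of a Chern class with a class of smaller codimension. We conclude by induction on the codimension, which starts by Lemma~\ref{lem:pure}(iv).
\end{proof}

\section{Jets along divisors}\label{sec:jets}

Until~\S\ref{ss:nodal}, $X$ is a smooth weighted hypersurface with $\iota\ge1$ that satisfies~\eqref{eq:main}. We write $\lambda\cdot f=(\lambda^{w_i}f_i)$. For a tuple of power series $f=(f_i)$ we put $\ord f=\min(\ord f_i/w_i)$.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item If $F(f)\equiv0\bmod t^r$, then $\ord f\ge r/d$ or $\ord f\in\ZZ$. In particular, if also $f(0)=0$, then $\ord f\ge\min(1,r/d)$.
\item For $0<\delta<d$ the integer $\varepsilon(\delta)=\delta-\sum_i\lfloor\delta w_i/d\rfloor$ is positive.
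\end{enumerate}
\end{lemma}

\begin{proof}
If $\nu=\ord f<r/d$, then the coefficients of $t^{\nu w_i}$ in the $f_i$ form a point of~$\hX$ fixed by $\exp(2\pi\sqrt{-1}\,\nu)\in G$. This proves~(i). Since $G$ acts freely, the weights greater than~$1$ are pairwise coprime and divide~$d$. Each is less than~$d$, so their sum is less than~$d$. This proves~(ii).
\end{proof}

\subsection{Families and operations}
Let $C=\PP^1$ with coordinate~$t$. We call $0$ and~$\infty$ the \emph{poles}, and let $\TT=\Gm$ act on~$C$ by rotation. Let $S_k=\PP^k$ be the space of effective divisors of degree~$k$ on~$C$.

A \emph{family} is a triple $(T,L,D)$. Here $T$ is a product of spaces~$S_m$, $L$ is a line bundle on $T\times C$, and $D$ is a nonnegative combination of the tautological divisors and the poles. All divisors on $T\times C$ below are of this kind. The degrees $e$ of~$L$ and $k$ of~$D$ on the fibres are the \emph{degree} and the \emph{level} of the family.

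Choose divisors $D_i\ge D$, and let $J\to T$ be the vector bundle with fibres $\bigoplus_iH^0(D_i,L^{w_i})$. Put
\[
N(L,D)=\{f\in J\mid F(f)|_D=0\}.
\]
A \emph{class of the family} is an element of $\rP^G(N(L,D))$. Only the underlying closed subset of~$J$ matters. By Lemma~\ref{lem:pure}(i) the group of classes does not depend on the~$D_i$, so we take them as large as we need. Twisting $L$ by a line bundle from~$T$ does not change the quotient stacks by~$G$, and we identify families that differ by such a twist. Then every family is pulled back from the \emph{universal family} over~$S_k$, with $L=\cO(e)$. We denote its space by~$N_{e,k}$.

The virtual bundle
\[
\cT=T_T+\sum_iR\Gamma(C,L^{w_i})-R\Gamma(C,L^d(-D))
\]
on~$T$ is $G$-equivariant, with $G$ scaling~$L$. The \emph{index} of a homogeneous class~$\xi$ is
\begin{equation}\label{eq:index}
\ind\xi=2(\rk\cT-n-1)-\codim_J\xi=2(\dim T+\iota e+k)-\codim_J\xi .
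\end{equation}

We use three operations on classes. They commute with each other, are transitive, and preserve the index.
\begin{itemize}
\item \emph{Direct image} along a $\TT$-equivariant map $T\to T_1$, when $(L,D)$ is pulled back from~$T_1$.
\item \emph{Raising the level} from $D$ to $D+D'$. On $N(L,D)$ the expression $F(f)$ is a section of the bundle $H^0(D',L^d(-D))$, with zero locus $N(L,D+D')$. We apply its localized Euler class.
\item \emph{Adding base points} along a divisor~$B$. This is the direct image under the closed embedding $N(L(-B),D)\to N(L,D+dB)$ induced by $L(-B)\subset L$.
\end{itemize}

\subsection{Symmetric families}
Let $\pi\colon C\to\bar C\cong\PP^1$ be the quotient by $t\mapsto-t$. A \emph{symmetric family} is defined as above, with two changes. The tautological divisors are pulled back from~$\bar C$, and we are given a lift~$\theta$ of $t\mapsto-t$ to an involution of~$L$. We replace $J$, $N(L,D)$ and~$\cT$ by their invariant parts $J^\theta$, $N^\theta(L,D)$ and~$\cT^+$. Classes, their index and the three operations are defined as before, using invariant parts.

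A pole is \emph{twisted} if $\theta$ acts by~$-1$ on the fibre of~$L$ there. Let $\tau$ be the sum of the twisted poles. Then $L(-\tau)=\pi^*\bar L$, where $\bar L$ has degree $\bar e=(e-\deg\tau)/2$. At a twisted pole contained in~$D$, the value of any $f\in N^\theta(L,D)$ is a zero of~$F$ fixed by $-1\in G$, so it vanishes. If $D\ge d\tau$, Lemma~\ref{lem:order}(i) shows that $f$ is obtained by adding base points along~$\tau$. Therefore
\begin{equation}\label{eq:descent}
N^\theta(L,D)=N(\bar L,\bar D)\qquad\text{if }D\ge d\tau,
\end{equation}
where $\bar D$ is the least divisor on~$\bar C$ with $\pi^*\bar D\ge D-d\tau$. This identification preserves the index.

\subsection{The main estimate}\label{ss:estimate}
We treat two cases together. In the \emph{plain case} we put $\cN=N_{e,k}$, $\bar C=C$, $\pi=\mathrm{id}$ and $\bar e=e$, and no pole is twisted. In the \emph{symmetric case} $\cN$ is the space of a symmetric family with $L=\cO(e)$ over a component of the set of invariant divisors in~$S_k$.

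Let $(D,f)\in\cN$ and $p\in\bar C$. Let $r_p$ be the multiplicity of~$D$ at a point over~$p$. For $p$ not twisted, put $\bar r_p=\lceil r_p/2\rceil$ if $\pi$ is ramified over~$p$, and $\bar r_p=r_p$ otherwise. Near such a point $f$ is a jet on~$\bar C$ satisfying $F(f)=0$ to order~$\bar r_p$. If $r_p>0$, we call this point \emph{regular} when $f(p)\ne0$ and \emph{singular} when $f(p)=0$. A point with $r_p>0$ which is not a pole is \emph{floating}.

We stratify $\cN$ by recording the multiplicities and the regular or singular nature of the points. The poles are recorded individually and the floating points are unordered. On each stratum the sum $\bar k=\sum\bar r_p$ over the points that are not twisted is constant.

\begin{proposition}\label{prop:estimate}
Let $\rho$ be a nonzero linear function on the classes of index~$a$ in $\rP^G(\cN)$. Assume that $\rho$ vanishes
\begin{itemize}
\item[\rm(a)] on direct images of classes obtained by raising the level by $D'\ne0$, or by adding base points along $B\ne0$;
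\item[\rm(b)] on classes supported on the locus $r_p\ge d-1$, for each twisted pole~$p$.
\end{itemize}
Then $\rho$ is nonzero on a class supported on the closure of a stratum for which
\begin{equation}\label{eq:estimate}
a\le2\iota\Big(\bar e-\frac{\bar k}{d-1}\Big).
\end{equation}
The inequality is strict if some pole is twisted or has $r_p>0$ on this stratum.
\end{proposition}

\begin{proof}
Order the strata by the number of floating points, and then by the number of regular points. Initial segments are closed, and two strata with the same pair of numbers do not meet each other's closures. Let $\cZ$ be a first stratum whose closure supports a class on which $\rho\ne0$. Then $\rho$ vanishes on classes supported on earlier strata, and descends to a nonzero function on $\rP^G(\cZ)$.

\emph{Step~1.} By~(b), a twisted pole has $r_p\le d-2$. A singular point has $r_p<d$. Indeed, otherwise let $B$ be the sum of all points of~$C$ over the singular points with $r_p\ge d$. By Lemma~\ref{lem:order}(i) the stratum lifts to $N(L(-B),D-dB)$, taken over the space of pairs $(B,D-dB)$. So its classes extend to classes obtained by adding base points, contrary to~(a).

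Lemma~\ref{lem:order}(i) now describes the possible jets. At a singular point they form the linear space $\ord f\ge\bar r_p/d$ of jets on~$\bar C$. At a twisted pole they form the linear space $\ord f\ge r_p/d$ of invariant jets on~$C$. At a regular point they form a tower of affine bundles over~$\hX$. Hence $\cZ$ is a tower of affine bundles over
\[
U=(\hX^\kappa\times\Omega)/\Gamma .
\]
Here $\kappa$ is the number of regular points, $\Omega$ is the ordered configuration space of the floating points in $\bar C\setminus\{0,\infty\}$, and $\Gamma$ permutes floating points with the same data.

\emph{Step~2.} Every regular point has $\bar r_p=1$, and $\rho$ vanishes on the pullbacks of degenerate classes of~$U$.

To see this, distinguish some of the regular points and lower their multiplicities. Work over the product of symmetric powers that parametrizes the points of each kind, with the distinguished points counted as separate kinds. Over the open subset where the floating points are distinct and are not poles, let $\cZ_1$ be defined by the same conditions as~$\cZ$ but with the lowered multiplicities. We impose no condition at a point whose multiplicity has become zero.

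Extend a class of~$\cZ_1$ to its closure, raise the level to the original one, and push forward to~$\cN$. The result is killed by~$\rho$ and is supported on $\cZ$ and earlier strata. Since $\hX$ is smooth, the added equations are transversal at regular points. So the restriction of the result to~$\cZ$ is obtained by pullback from~$\cZ_1$ and direct image. If some regular points had $\bar r_p>1$, then lowering all of them to multiplicity~$1$ would give all classes of~$\cZ$, which is impossible. Lowering multiplicities to~$0$ gives all degenerate classes.

\emph{Step~3.} By Lemma~\ref{lem:cone} and Proposition~\ref{prop:lef} we obtain $a\le\ind[\cZ]-\kappa n$. If $m$ is the number of floating points, then~\eqref{eq:index} and~\eqref{eq:descent} give
\[
\ind[\cZ]=2\iota\bar e+2m-2\sum_pc_p,
\]
with the following local terms. At a point that is not twisted, $c_p$ is the codimension of the set of possible jets minus~$\bar r_p$. So $c_p=0$ at a regular point, and at a singular point
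\[
c_p=\sum_i\lceil\bar r_pw_i/d\rceil-\bar r_p=\iota+\varepsilon(d-\bar r_p)\ge\iota+1 .
\]
At a twisted pole the exponents occurring in $F(f)$ have the parity of~$d$, so we may assume that $r_p=d-2\delta$ with $\delta\ge1$. Compared with multiplicity~$d$, there are $\delta$ fewer invariant equations and $\sum\lfloor\delta w_i/d\rfloor$ more free coefficients. So $c_p=\varepsilon(\delta)\ge1$.

Thus we bound $a$ by starting from $2\iota\bar e$ and subtracting a contribution for each point. A floating regular point contributes $n-2$, which is at least $2\iota/(d-1)$ by~\eqref{eq:main}. A floating singular point contributes at least $2\iota\ge2\iota\bar r_p/(d-1)$. A regular or singular pole contributes $2$ more than a floating point with the same~$\bar r_p$, and a twisted pole contributes at least~$2$. The proposition follows.
\end{proof}

\section{Counting modulo two}\label{sec:sigma}

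Fix a point $x\in\hX$. In a family of degree~$0$, with $L$ trivial, the constant jet~$x$ is a section of $N(L,D)\to T$, and this map is smooth along the section. So for a class~$\xi$ we can forget the $G$-action and form $x^*\xi\in H^*(T)$.

In a family with $L=\cO(e)$, a point $(D,f)$ is called \emph{monomial} if $D$ is supported at the poles and $f$ is the jet of $b\cdot x$, where $b\in H^0(C,L)$ vanishes only at the poles.

\begin{theorem}\label{thm:sigma}
There is a linear function $\sigma$ with values in~$\FF_2$, defined on the classes of all families, with the following properties.
\begin{enumerate}
\item It vanishes on classes of nonzero index, and in negative degree. In degree~$0$ it is given by $\sigma(\xi)=\int_Tx^*\xi$.
\item It is invariant under the three operations.
\item If a closed $G\times\TT$-invariant subset $Z\subset N(L,D)$ has no monomial points, then $\sigma$ vanishes on $\CH^G(Z)$.
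\end{enumerate}
\end{theorem}

In degrees $e\le0$ we define $\sigma$ by~(i). Then~(ii) holds in these degrees, because the equations are transversal along the constant jet, and this jet has no base points. The rest of the section is an induction on~$e$.

\subsection{Localization}
Let $e\ge1$, and suppose that $\sigma$ is defined and satisfies (i) and~(ii) in degrees less than~$e$. For a class of a symmetric family of degree at most~$e$ we define $\sigma^\theta$ as follows: raise the level so that $D\ge d\tau$, use~\eqref{eq:descent}, and apply~$\sigma$. This makes sense because $\bar e<e$.

By~(ii) the result does not depend on the choice of level, and $\sigma^\theta$ is invariant under the three operations. For base points it is enough to note that adding a twisted pole of~$L$ does not change the descended class, while adding an untwisted pole of~$L$, or a divisor pulled back from~$\bar C$, adds base points on~$\bar C$.

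Now take a family of degree at most~$e$, with a $\TT$-linearization of~$L$, and a class $\xi\in\rP^{G\times\TT}(N(L,D))$. Let $u$ be the first Chern class of the standard character of~$\TT$. Let $T'$ be a component of the fixed locus of $-1\in\TT$ in~$T$, and let $\theta$ be one of the two elements $(\pm1,-1)\in G\times\TT$. These data define a symmetric family over~$T'$. Let $i\colon J^\theta\to J$ be the inclusion. Restricting the group to $G\times\langle\theta\rangle$, we get
\[
i^!\xi\in\rP^G(N^\theta(L,D))[u].
\]
Write $\cT|_{T'}=\cT^++\cT^-$ according to the eigenvalues of~$\theta$. The equivariant Euler class $\eu(\cT^-)$ is a Laurent series in $u^{-1}$ with leading term $u^{\rk\cT^-}$. Put
\begin{equation}\label{eq:Sigma}
\Sigma(\xi)=\sum_{T',\,\theta}\sigma^\theta\big(\eu(\cT^-)^{-1}\,i^!\xi\big),
\end{equation}
where $\sigma^\theta$ is applied to the coefficients of the powers of~$u$. Twisting $L$ by a linearized line bundle from~$T$ only permutes the terms.

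The function $\Sigma$ is $\FF_2[u]$-linear. By~\eqref{eq:index}, the coefficient of~$u^j$ in the argument of~$\sigma^\theta$ has index $\ind\xi+2j$. Hence $\Sigma(\xi)=0$ if the index is odd, and otherwise
\begin{equation}\label{eq:homog}
\Sigma(\xi)\in\FF_2\cdot u^{-\ind\xi/2}.
\end{equation}

\begin{lemma}\label{lem:Sigma}
The function $\Sigma$ is invariant under the three operations. In degrees at most~$0$ it takes values in $\FF_2[u]$, and its constant term is~$\sigma$.
\end{lemma}

\begin{proof}
The class $u$ is nilpotent on the part of~$T$ where $-1$ acts freely. So after restricting to $G\times\langle\theta\rangle$ and inverting~$u$, every class is a direct image of classes lying over the components~$T'$. Gysin restriction to~$T'$ multiplies these classes by the Euler class of the normal bundle of~$T'$, which cancels the contribution of $T_T$ to $\eu(\cT^-)$. Invariance under direct images follows.

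Raising the level adds the bundle $\mathscr E=H^0(D',L^d(-D))$ to~$\cT$. On $N^\theta$ the section $F(f)$ lies in~$\mathscr E^+$. So the effect on $i^!\xi$ is to raise the level in the symmetric family and to multiply by $\eu(\mathscr E^-)$. This factor cancels in~\eqref{eq:Sigma}.

Adding base points is the direct image under an inclusion of jet bundles. Its normal bundle $\bigoplus H^0(w_iB,L^{w_i})$ is the change in~$\cT$. By the excess intersection formula, the effect on $i^!\xi$ is to multiply by the Euler class of the anti-invariant part of this bundle and to add base points. This factor cancels too.

In negative degree all terms of~\eqref{eq:Sigma} vanish. In degree~$0$, take $L$ trivial. The choice of~$\theta$ with two twisted poles has $\bar e=-1$ and contributes nothing. Near the constant jet, $N(L,D)\subset J$ is smooth with normal bundle $\mathscr E=H^0(D,\cO)$. For the other choice of~$\theta$ we have $\cT^-=N_{T'/T}+\mathscr E^-$. The excess intersection formula and the localization formula on~$T$ give
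\[
\Sigma(\xi)=\sum_{T'}\int_{T'}\frac{x^*\xi}{\eu(N_{T'/T})}=\int_Tx^*\xi\in\FF_2[u].\qedhere
\]
\end{proof}

\subsection{Absence of poles}
We include the following two statements, for all degrees $e'<e$, in the induction hypothesis.
\begin{itemize}
\item[$(\mathrm V_{e'})$] The function $\sigma^\theta$ vanishes on symmetric families of degree~$e'$ and level less than $(d-1)e'$.
\item[$(\mathrm P_{e'})$] In degree~$e'$ the function $\Sigma$ takes values in $\FF_2[u]$, and its constant term is~$\sigma$.
\end{itemize}
For $e'\le0$ the first is vacuous and the second is in Lemma~\ref{lem:Sigma}. Every class has a $\TT$-equivariant lift by Lemma~\ref{lem:pure}(ii). So the two statements together imply that
\begin{equation}\label{eq:low}
\sigma=0\quad\text{on families of degree $e'$ and level less than $(d-1)e'$.}
\end{equation}

\begin{lemma}\label{lem:V}
The statement $(\mathrm V_e)$ holds.
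\end{lemma}

\begin{proof}
Suppose not, and let $k<(d-1)e$ be the least level at which $\sigma^\theta\ne0$. Taking a direct image, we may assume that we are in the symmetric case of~\S\ref{ss:estimate}. We check the assumptions of Proposition~\ref{prop:estimate} for $\rho=\sigma^\theta$ and $a=0$.

Classes obtained by raising the level are killed by the minimality of~$k$. Classes obtained by adding $j\ge1$ base points come from degree $e-j$ and level $k-dj<(d-1)(e-j)$, so they are killed by $(\mathrm V_{e-j})$. For~(b), raise the level by the twisted pole~$p$. The result is obtained by adding the base point~$p$ to a class of degree $e-1$ and level $k+1-d<(d-1)(e-1)$, so it is killed too.

We get a stratum satisfying~\eqref{eq:estimate}, and we claim that $\bar k<(d-1)\bar e$. This is clear if the inequality~\eqref{eq:estimate} is strict. Otherwise no pole is twisted or lies in~$D$. Then $\bar k=k/2$ and $\bar e=e/2$, and the claim holds again.

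Take a class supported on the closure of this stratum, and raise its level by $\sum(d-r_p)p$, the sum being over the twisted poles. By~\eqref{eq:descent} it becomes a class of degree~$\bar e$ and level~$\bar k$. By~\eqref{eq:low} it is killed by~$\sigma$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:P}
In degree~$e$ the function $\Sigma$ takes values in $\FF_2[u]$.
\end{lemma}

\begin{proof}
By~\eqref{eq:homog} we must show that $\Sigma$ vanishes on classes of positive index. It is enough to consider universal families. Suppose this fails, and let $k$ be the least level at which it fails. By Lemma~\ref{lem:pure}(iv) there is a greatest index $a>0$ in which $\Sigma\ne0$ on $\rP^{G\times\TT}(N_{e,k})$. In this index $\Sigma$ kills the multiples of~$u$. By Lemma~\ref{lem:pure}(ii), $u^{a/2}\Sigma$ descends to a nonzero function~$\rho$ on the classes of index~$a$ in $\rP^G(N_{e,k})$.

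The three operations are compatible with equivariant lifts. So $\rho$ satisfies assumption~(a) of Proposition~\ref{prop:estimate}, by Lemma~\ref{lem:Sigma}, the minimality of~$k$, and $(\mathrm P_{e'})$ for $e'<e$. In the plain case~\eqref{eq:estimate} gives $k<(d-1)e$. But then every term of~\eqref{eq:Sigma} vanishes by Lemma~\ref{lem:V}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
In degree~$e$ we define $\sigma(\xi)$ to be the constant term of $\Sigma(\tilde\xi)$, where $\tilde\xi$ is a $\TT$-equivariant lift of~$\xi$. Two lifts differ by a multiple of~$u$, so this is well defined by Lemma~\ref{lem:P}. Properties (i) and~(ii) follow from~\eqref{eq:homog} and Lemma~\ref{lem:Sigma}. This completes the inductive construction.

We prove~(iii) by another induction on~$e$. Let $e=0$. The preimage of~$Z$ under the section~$x$ is a closed $\TT$-invariant subset of~$T$ without fixed points. So it is empty, and $\sigma$ vanishes on~$Z$.

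Let $e\ge1$. An element of $\CH^G(Z)$ lifts to $\CH^{G\times\TT}(Z)$. Each term of~\eqref{eq:Sigma} is then a value of~$\sigma$ on an algebraic class of smaller degree. This class is supported on the set~$\bar Z$ obtained from $Z\cap J^\theta$ by raising the level at the poles and applying~\eqref{eq:descent}. The set $\bar Z$ is invariant under~$G$ and under the rotations of~$\bar C$. A monomial point of~$\bar Z$ would give a monomial point of~$Z$. So the term vanishes by induction.
\end{proof}

\section{Irrationality}\label{sec:proofs}

\subsection{The cycle of a ruling}\label{ss:ruling}
Suppose that $X$ is ruled. Then there is a birational morphism $\phi\colon Y\times\PP^1\to X$, where $Y$ is a smooth closed subvariety of some~$\CC^m$. After shrinking~$Y$ we may assume that $\phi^*\cO_X(1)\cong\cO(e)$ with $e\ge1$. So $\phi$ lifts to a map
\[
\Phi\colon Y\times(\CC^2\setminus0)\to\hX,\qquad\Phi(y;\lambda a,\lambda b)=\lambda^e\cdot\Phi(y;a,b),
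\]
which extends by zero to $Y\times\CC^2$.

Let $F_0$ be the derivative of~$F$ along the first basis vector $\mathbf e_0\in\CC^{n+2}$. Choose a weighted homogeneous polynomial~$g$ of degree $h\ge d$, divisible by~$F_0$ and nonzero on~$X$, such that $\phi^{-1}$ is regular on $\{g\ne0\}$ with values in $Y\times\Gm$. Replacing $g$ by a power, we can write the coordinates of $\phi^{-1}$ as
\[
y_i=g_i/g\quad(1\le i\le m),\qquad a/b=g_0/g,
\]
with polynomials~$g_i$ of degree~$h$. Fix a point $x=\Phi(y^\circ;\mu^\circ,1)$ with $g(x)\ne0$. Let $\sigma$ be the function given by Theorem~\ref{thm:sigma} for this point.

Consider the family over $T=S_{he}\times C$, with points $(E,s)$, given by $L=\cO(e)$ and $D=3E+[0]$. Let $\ell_s$ be a section of $\cO(1)$ vanishing at~$s$. Define a closed subset $Z'\subset N(L,D)$ by
\begin{equation}\label{eq:Z}
g(f)|_E=0,\qquad g_i(f)|_E=0\quad(1\le i\le m),\qquad \ell_s\,g_0(f)|_{E+[0]}=0 .
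\end{equation}
Let $Z$ be the closure of $Z'\cap\{s\ne0,\infty\}$. It is invariant under $G\times\TT$.

Let $z$ be the monomial point with $E=he[0]$, $s=0$ and $f=t^e\cdot x$. Over the point $(he[0],0)\in T$, consider the jets $t^e\cdot f'$ with $F(f')\equiv0\bmod t^{3he+1-de}$. They form a closed set which is smooth at~$z$. Let $R$ be its component through~$z$. It is obtained by adding the base points $e[0]$ to a family of degree~$0$ over a point. So Theorem~\ref{thm:sigma} gives
\begin{equation}\label{eq:R}
\sigma[R]=1 .
\end{equation}

\begin{proposition}\label{prop:local}
The monomial points of~$Z$ form the $G$-orbit of~$z$. Near~$z$ the variety~$Z$ is smooth, the function~$s$ is a submersion, and its zero locus is~$R$.
\end{proposition}

\begin{proof}
\emph{Step~1.} Consider a monomial point of~$Z$. Using~$G$ we may assume that $f=t^j\cdot x$, with $0\le j\le e$. The first condition in~\eqref{eq:Z} gives $E\le hj[0]+h(e-j)[\infty]$, and equality holds for degree reasons. Since $g_0(x)\ne0$, the last condition gives $s=0$.

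Let $\cB$ be the Banach algebra of functions continuous on the disc $|t|\le1$ and holomorphic inside. Its norm can be computed on the boundary circle. Take a point $(E,s,f)\in Z$ close to our monomial point, with $s\ne0$. Let $r$ be the monic equation of the part of~$E$ near~$0$. Represent the jet near~$0$ by a tuple of polynomials~$f$ close to $t^j\cdot x$. Then $F(f)=tr^3c$ with $c\in\cB$ small, and $g(f)/r$ is a unit of~$\cB$ close to $g(x)$. As $F_0$ divides~$g$, the function $\eta=tr^3/F_0(f)$ lies in $tr^2\cB$. For $\epsilon\in\cB$ we have
\begin{equation}\label{eq:newton}
F(f+\epsilon\eta\,\mathbf e_0)=tr^3\big(c+\epsilon+\epsilon^2Q(\epsilon)\big),
\end{equation}
where $Q$ is a polynomial with bounded coefficients in~$\cB$. So for a suitable small~$\epsilon$ the tuple $\tilde f=f+\epsilon\eta\,\mathbf e_0$ satisfies $F(\tilde f)=0$ and $\tilde f\equiv f\bmod tr^2$.

By~\eqref{eq:Z} the functions
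\[
y_i=\frac{g_i(\tilde f)}{g(\tilde f)},\qquad\mu=\frac{(t-s)\,g_0(\tilde f)}{t\,g(\tilde f)}
\]
belong to~$\cB$. They are close to the constants $y_i^\circ$ and~$\mu^\circ$, and $y=(y_i)$ maps the disc to~$Y$. By the choice of the~$g_i$ we have
\begin{equation}\label{eq:lift}
\tilde f=\lambda\cdot\Phi(y;\mu t,t-s)
\end{equation}
for a meromorphic function~$\lambda$, which is close to $t^{j-e}$ on the circle. Since $s\ne0$, the map $\Phi(y;\mu t,t-s)$ takes values in~$\hX$, so $\lambda$ has no poles. By the argument principle $j=e$, and then $\lambda$ is close to~$1$ in~$\cB$. In particular, our monomial point is~$z$.

\emph{Step~2.} Conversely, take $(s,y,\mu,\lambda,\epsilon)$ near $(0,y^\circ,\mu^\circ,1,0)$, where $y\in\cB^m$ maps the disc to~$Y$ and $\mu,\lambda,\epsilon\in\cB$. Define $\tilde f$ by~\eqref{eq:lift}. Let $E$ be the divisor of $g(\tilde f)$ in the disc, with monic equation~$r$. Put
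\[
f=\tilde f+\epsilon\,\frac{tr^3}{F_0(\tilde f)}\,\mathbf e_0 .
\]
The computation~\eqref{eq:newton} shows that $F(f)|_D=0$. The conditions~\eqref{eq:Z} hold because they hold for~$\tilde f$. So we obtain a holomorphic map
\[
\Psi\colon(s,y,\mu,\lambda,\epsilon)\longmapsto(E,s,f)
\]
from a Banach manifold to~$Z'$. By continuity it takes values in~$Z$, and it sends the base point to~$z$. By Step~1, the image of any neighbourhood of the base point contains all points of~$Z$ with $s\ne0$ that are close enough to~$z$. Here we use that $F_0(\tilde f)/F_0(f)\in\cB$ in Step~1, which holds because $\tilde f\equiv f\bmod r^2$.

For $s=0$ we have $E=he[0]$ and $f=t^e\cdot f'$, where
\[
f'=\tilde f'+\epsilon\,\frac{t^{3he+1-de}}{F_0(\tilde f')}\,\mathbf e_0,\qquad\tilde f'=\lambda\cdot\Phi(y;\mu,1).
\]
The map $Y\times\CC\times G\to\hX$ given by the formula for~$\tilde f'$ is a local isomorphism at $(y^\circ,\mu^\circ,1)$. So the restriction of~$\Psi$ to $\{s=0\}$ is a submersion to~$R$.

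\emph{Step~3.} Near the base point, the values of~$\Psi$ lie within distance $O(|s|)$ of~$R$. Hence $Z\cap\{s=0\}=R$ near~$z$. No component of~$Z$ lies in $\{s=0\}$, so $\dim_zZ=\dim R+1$. The rank of $d\Psi$ is at most this number near the base point, and by Step~2 it is at least this number. So the rank is constant. The image of a small neighbourhood of the base point is therefore a submanifold on which $s$ is a submersion. It contains a dense subset of a neighbourhood of~$z$ in~$Z$, so it coincides with $Z$ near~$z$.
\end{proof}

\subsection{Smooth varieties}\label{ss:smooth}

\begin{proof}[Proof of Theorem~\ref{thm:wh}]
If $\iota\le0$, then $K_X$ is nef and $X$ is not uniruled. So let $\iota\ge1$, and suppose that $X$ is ruled. Replace the variety~$Z$ of~\S\ref{ss:ruling} by its component through~$z$. The fibres $Z_0$ and $Z_\infty$ of $s\colon Z\to\PP^1$ define the same element of $\CH^G(Z)$. Their components are $G\times\TT$-invariant.

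By Proposition~\ref{prop:local}, $Z_\infty$ has no monomial points, and $[Z_0]$ is the sum of~$[R]$ and of components without monomial points. Now Theorem~\ref{thm:sigma}(iii) and~\eqref{eq:R} give
\[
0=\sigma[Z_\infty]=\sigma[Z_0]=\sigma[R]=1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
We have $\iota=n-1$. For $d=6$ the inequality~\eqref{eq:main} holds when $n\ge3$, and for $d=4$ it holds when $n\ge4$. A smooth quartic double solid is irrational by~\cite{Vo}. It is not ruled, because a ruled rationally connected threefold is rational.
\end{proof}

Let us also justify the comment after Theorem~\ref{thm:wh}. We have $\iota=n+2-d+\sum(w_i-1)$, and the weights greater than~$1$ are pairwise coprime proper divisors of~$d$. It follows that $\iota\le n-2$ whenever $d\ge4$, except for the two del Pezzo series. So~\eqref{eq:main} holds in all these other cases.

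\subsection{Nodal varieties}\label{ss:nodal}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}]
Nodes are canonical singularities, so we may again assume that $\iota\ge1$. The point~$x$ chosen in~\S\ref{ss:ruling} is smooth. The smoothness of all of~$X$ was used only in Proposition~\ref{prop:estimate}, so it is enough to extend that proposition. We now call a point~$p$ regular if $f(p)$ lies in the smooth locus $\hX^\circ$ of~$\hX$.

First we check that $\hX^\circ$ is $n$-good. The smooth locus $X^\circ\subset X$ is homotopy equivalent to the complement of the vanishing spheres in~$X'$. Their classes are independent over every field. So $H^i(X^\circ)=H^i(X')$ for $i<n$, with coefficients in any field, and these groups are spanned by powers of the hyperplane class. Let $\tilde X$ be the blowup of the nodes, with exceptional divisor~$\tilde E$. For $i<n$ we get exact sequences
\[
0\to H^{i-2}(\tilde E)\to H^i(\tilde X)\to H^i(X^\circ)\to0 .
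\]
Using also duality and the Euler characteristic, we see that the Betti numbers of~$\tilde X$ do not depend on the field. So $\tilde X$ is torsion-free. The proof of Lemma~\ref{lem:cone} now applies to the $\PP^1$-bundle over~$\tilde X$, if we add the preimage of~$\tilde E$ to~$V_1$.

There is one new kind of point, at which $f(p)$ lies over a node. Write $r=\bar r_p$. In suitable coordinates $(\lambda,\zeta)\in G\times\CC^{n+1}$ we have $F=\lambda^dq(\zeta)$, where $q$ is a nondegenerate quadratic form. Put $\nu=\min(\ord\zeta,\lceil r/2\rceil)\ge1$, and record $\nu$ in the stratification. Define the depth of a point to be $0$ if it is regular, $\nu$ if it is of the new kind, and $k+1$ if it is singular. Depth is upper semicontinuous. Order the strata with the same number of floating points by decreasing total depth. The value $\lambda(p)\in G$ is included in~$\Omega$, which remains open in a representation. There are two cases.

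If $2\nu\ge r$, the possible jets~$\zeta$ form a linear space, and $c_p=(n+1)\lceil r/2\rceil-r$. A floating point of this kind contributes $2c_p-2\ge r(n-2)$.

If $2\nu<r$, the possible jets~$\zeta$ form a tower of affine bundles over the punctured cone $\{q=0\}\setminus0$, by taking the leading coefficient. This cone is $(n-1)$-good by Lemma~\ref{lem:cone}, and we include it among the factors~$Y_i$. On the locus $\ord\zeta=\nu$, all equations after the first $2\nu$ are transversal. Step~2 of the proof of Proposition~\ref{prop:estimate} therefore shows that $r=2\nu+1$. Lowering $r$ to $2\nu$, it also shows that $\rho$ kills the classes that are degenerate in this factor. Here $c_p=(n-1)\nu$, so a floating point of this kind contributes
\[
2c_p-2+(n-1)=r(n-1)-2\ge r(n-2).
\]

In both cases the contribution is at least $2\iota r/(d-1)$, and it is larger by~$2$ at a pole. So Proposition~\ref{prop:estimate} holds, and $X$ is not ruled.

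Finally, the one-nodal del Pezzo varieties of given dimension and of degree~$1$ or~$2$ form an irreducible family. It degenerates to a hypersurface with an $\mathrm A_2$ singularity, which is versally deformed by the hypersurfaces of the same degree. So the vanishing cycle has intersection number $\pm1$ with another class. It is therefore primitive, and the theorem applies.
\end{proof}

\end{document}
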